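\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\N}{\nabla}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\HH}{\mathcal H}
\newcommand{\VV}{\mathcal V}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\rr}{\mathsf r}
\newcommand{\DD}{\mathsf D}
\newcommand{\qi}{\mathbf i}
\newcommand{\eps}{\varepsilon}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
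\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[Energy identity and concentration for the Yang-Mills flow]{Energy identity and finite time concentration for the Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the energy identity for Yang-Mills flow in all dimensions $n\geq4$. At every time, and away from a set of dimension at most $n-5$, the density along the singular set of a sequence of solutions is a finite sum of energies of Yang-Mills connections on $S^4$. The same method bounds the Hessian of the curvature in $L^1$. For each $n\geq5$ we then construct a smooth solution of bounded energy on a Euclidean ball whose energy concentrates on an $(n-4)$-dimensional disc in finite time. This disproves a conjecture of Waldron in the generality in which it was stated.
\end{abstract}
\maketitle

\section{Introduction}

Let $E\to(M^n,g)$ be a metric vector bundle over a Riemannian manifold without boundary. The Yang-Mills flow
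\[
\frac{\partial\N_t}{\partial t}=-D^*_{\N_t}F_{\N_t}
\]
deforms a connection on $E$ along the steepest descent of $\YM(\N)=\frac12\int_M|F_\N|^2\,dV$. In dimension four a singularity requires concentration of energy \cite{Struwe}, and Waldron \cite{W1} proved that this never happens in finite time. For $n\geq5$ finite time singularities do occur \cite{Gastel,Naito,Weinkove}.

Building on \cite{HongTian}, Kelleher and Streets \cite{KS} showed that a sequence of solutions with bounded energy subconverges, modulo gauge, away from a closed set $\Sigma$ of locally finite $(n-2)$-dimensional parabolic Hausdorff measure. They stratified $\Sigma$, and proved that if energy is lost in the limit then at least one Yang-Mills connection on $S^4$ bubbles off. Waldron \cite{W2} showed that each time slice $\Sigma_t$ has locally finite $\HH^{n-4}$ measure, and is rectifiable if the dissipation does not concentrate at time $t$. For limits at infinite time see also \cite{CCH}. These results leave open whether the bubbles account for all of the lost energy, and whether a single solution can lose energy in finite time.

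In this paper we address both questions. We say that a solution has \emph{energy at most $\Lambda$} if it is smooth on $M\times[-1,0)$ and $\YM(\N_t)\leq\Lambda$ for all $t$. On a closed manifold this is just a bound on the initial energy. The first main result is the energy identity. Below, $\mu_{t-}$ is the left limit at time $t$ of the limiting energy measures, $\Theta$ is their Gaussian density, and $\N^\infty_t$ is the smooth limit away from $\Sigma$. Precise definitions are in \S\ref{s:back}.

\begin{thm}\label{t:identity}
Fix $n\geq4$, and let $\{\N^i_t\}$ be solutions to Yang-Mills flow with energy at most $\Lambda$. After passing to a subsequence, the following hold for every $t\in(-1,0]$.
\begin{enumerate}
\item The set $\Sigma_t$ is $(n-4)$-rectifiable, and
\[
\mu_{t-}=\tfrac12|F_{\N^\infty_t}|^2\,dV+\Theta(\cdot,t)\,\HH^{n-4}\res\Sigma_t.
\]
\item There is a set $\mathcal Z_t\subset\Sigma_t$ of Hausdorff dimension at most $n-5$, empty if $n=4$, such that for every $x\in\Sigma_t\setminus\mathcal Z_t$ there are finitely many distinct bubbles $\BB_1,\dots,\BB_N$ at $(x,t)$, each a Yang-Mills connection on $S^4$, with
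\[
\Theta(x,t)=\sum_{k=1}^N\YM(\BB_k).
\]
\end{enumerate}
\end{thm}

The main assertion is (2), as part (1) is a modest extension of the argument of \cite{W2}. The dimension $n-5$ is optimal. Indeed, take the product of a shrinking soliton on $\R^5$ \cite{Gastel,Weinkove} with $\R^{n-5}$, and restrict it to a ball. This solution has an $(n-5)$-dimensional singular set at $t=0$, and it has no bubbles because $|F|\leq C/|t|$.

For sequences of Yang-Mills connections, Rivi\`ere \cite{Riviere} proved the identity at $\HH^{n-4}$-almost every point assuming an $L^1$ bound for $\N^2F$. Naber and Valtorta \cite{NV} established both the identity and this bound in general, using a quantitative decomposition into bubble and annular regions. The second main result is the corresponding bound for the flow.

\begin{thm}\label{t:hessian}
Fix $n\geq4$ and a compact set $K\subset M\times(-1,0]$. There are $C,R_0>0$, depending only on $K$, $g$, $\Lambda$ and the rank of $E$, such that every solution with energy at most $\Lambda$ satisfies
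\[
\int_{P_R(z)}\Big(|\N^2F|+|\N F|^{4/3}\Big)\,dV\,dt\leq CR^{n-2}\qquad\text{for all }z\in K,\ R\leq R_0.
\]
\end{thm}

Concentrating instantons show that neither exponent can be raised. The proof needs no decomposition. We integrate the Bochner formula for $|F|$, rather than $|F|^2$, with the help of a refined Kato inequality (cf.\ \cite{CV,Rade,SU}), and then apply a Hardy inequality weighted by the regularity scale. For time independent solutions this gives a short proof of the estimate of \cite{NV} for smooth connections. The weighted inequality also rules out energy in necks, and Theorem \ref{t:identity} then follows by the slicing method of \cite{Lin,LW,Tian}, which was also used in \cite{KS,Riviere}.

The third main result concerns a single solution. At the end of \cite[\S1]{W2}, Waldron conjectured that for any smooth solution of bounded energy on $M\times[0,T)$, with $T<\infty$, the singular set at time $T$ has zero $\HH^{n-4}$ measure and the defect measure vanishes. The manifold is not assumed to be compact or complete, and in this generality the statement is true for $n=4$ \cite[Theorem 1.1]{W1}. We show that it fails in every higher dimension.

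\begin{thm}\label{t:example}
Fix $n\geq5$. Let $B_1\subset\R^4\times\R^{n-4}$ be the Euclidean unit ball, and let $\mathcal D=B_1\cap(\{0\}\times\R^{n-4})$. There is a smooth solution $\N_t$, $-1\leq t<0$, on the trivial $SU(2)$ bundle over $B_1$ with
\[
\sup_t\YM(\N_t)+\int_{-1}^0\int_{B_1}|D^*F|^2\,dV\,dt<\infty,
\]
such that as $t\to0$ the curvature tends to zero locally uniformly away from $\mathcal D$, and
\[
\tfrac12|F_{\N_t}|^2\,dV\rightharpoonup E_1\,\HH^{n-4}\res\mathcal D.
\]
Here $E_1$ is the energy of the basic instanton. In particular the singular set at time $0$ is $\mathcal D$.
\end{thm}

The solution is a family of instantons along $\mathcal D$. Their scale and phase are given by a complex solution of the heat equation which vanishes identically at $t=0$, in the spirit of Tychonoff's example \cite{Tychonoff}. Bubbling along a submanifold was constructed for the semilinear heat equation in \cite{dPMW}, by a different mechanism.

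Our construction is local, and \emph{we do not decide the conjecture for closed manifolds}. Theorem \ref{t:example} shows that a proof in that case would have to be global. On closed manifolds Theorem \ref{t:identity} gives an exact formula for whatever energy is lost.

\begin{cor}\label{c:loss}
Fix $n\geq4$, let $M^n$ be closed, and let $\N_t$ be a smooth solution on $[0,T)$, where $T\leq\infty$. Let $\Sigma_T$ be the singular set at time $T$ and $\N_T$ the limit on its complement, taken along a suitable subsequence of any given sequence $t_i\to\infty$ if $T=\infty$. Then
\[
\lim_{t\to T}\YM(\N_t)=\YM(\N_T)+\int_{\Sigma_T}\sum_{k=1}^{N(x)}\YM(\BB_{x,k})\,d\HH^{n-4}(x),
\]
where the $\BB_{x,k}$ are distinct bubbles at $x$.
\end{cor}

\section{Background}\label{s:back}

Here we fix notation, recall the standard estimates for the flow, and define the objects appearing in Theorem \ref{t:identity}.

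\subsection{Notation and conventions}

We write $m=n-4$, $e=\frac12|F|^2$ and $\dot\N=\partial_t\N_t$. Hausdorff measure is normalized to agree with Lebesgue measure on $\R^m$. The parabolic distance is $\varrho((x,t),(x',t'))=\max\{d(x,x'),|t-t'|^{1/2}\}$, and $P_R(z)$ is the part of the open $\varrho$-ball about $z$ lying in $M\times[-1,0)$.

Through \S\ref{s:identity} we fix a compact set $K\subset M\times(-1,0]$. Estimates are asserted at points near $K$ and at scales below a small $R_0$. Constants may depend on $K$, $g$, $\Lambda$ and the rank of $E$.

Set $J_k=\langle\dot\N,\partial_k\hook F\rangle$ and $\mathcal T_{jk}=\langle\partial_j\hook F,\partial_k\hook F\rangle$. The flow equation and the Bianchi identity give
\begin{equation}\label{e:ident}
\partial_te=-|\dot\N|^2+\divg J,\qquad de=\divg\mathcal T-J.
\end{equation}
In particular, for $\psi\in C^1_c(M)$,
\begin{equation}\label{e:semi}
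\frac d{dt}\int\psi^2e\,dV\leq-\frac12\int\psi^2|\dot\N|^2\,dV+C\int|d\psi|^2e\,dV.
\end{equation}

\subsection{Entropy monotonicity and epsilon-regularity}

For $z_0=(x_0,t_0)$ let $\varphi$ be a radial cutoff function of a fixed small radius about $x_0$, and define
\[
G_{z_0}(x,t)=\frac{\exp\big(-d(x,x_0)^2/4(t_0-t)\big)}{(4\pi(t_0-t))^{m/2}},\qquad
\Phi_{z_0}(R)=\int_{M\times\{t_0-R^2\}}e\,G_{z_0}\varphi^2\,dV.
\]

\begin{thm}[\cite{Hamilton}, {\cite[Theorem 2]{HongTian}}, {\cite[\S2.1]{W2}}]
For $0<R_1\leq R_2\leq R_0$ with $t_0-R_1^2<0$, one has $\Phi_{z_0}(R_2)\leq C$ and
\begin{equation}\label{e:mono}
\Phi_{z_0}(R_1)+c\int_{t_0-R_2^2}^{t_0-R_1^2}\!\!\int_M\Big|\dot\N-\frac{x-x_0}{2(t_0-t)}\hook F\Big|^2G_{z_0}\varphi^2\,dV\,dt\leq\Phi_{z_0}(R_2)+CR_2,
\end{equation}
where $x-x_0$ is the position vector in normal coordinates at $x_0$.
\end{thm}

This is a local statement, and $t_0$ may be positive. Together with \eqref{e:semi} it gives
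\begin{equation}\label{e:growth}
\int_{B_R(x)\times\{t\}}e\,dV\leq CR^m,\qquad\int_{P_R(z)}|\dot\N|^2\,dV\,dt\leq CR^m.
\end{equation}
Hence the contribution to $\Phi_{z_0}(R)$ from outside $B_{LR}(x_0)$ tends to zero as $L\to\infty$, uniformly in $R$ and in the solution. We use this without comment when passing Gaussian integrals to limits.

\begin{thm}[{\cite[Theorem 4]{HongTian}}, {\cite[\S2.2]{W2}}, {\cite[Theorem 2.2]{Weinkove}}]\label{t:eps}
There are $\epsilon_0,\delta_0>0$ such that if $t_0\leq0$ and $\Phi_{z_0}(R)<\epsilon_0$, then $|F|\leq(\delta_0R)^{-2}$ on $P_{\delta_0R}(z_0)$. Moreover, if $|F|\leq\rho^{-2}$ on $P_\rho(z)$, then
\begin{equation}\label{e:deriv}
|\N^kF|(z)\leq C_k\,\rho^{-k-n-2}\int_{P_\rho(z)}|F|\,dV\,dt.
\end{equation}
\end{thm}

The first assertion is usually stated on a backward cylinder. The form above follows because, by \eqref{e:growth}, moving the center by $\delta R$ changes the Gaussian integral over the same time slice by $O(\delta)$. For \eqref{e:deriv}, the cited results bound all derivatives of $F$ at scale $\rho$ on a smaller cylinder. There $F$ solves a linear parabolic system with controlled coefficients, and \eqref{e:deriv} is the interior estimate for that system.

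\subsection{Limit measures}

Let $\{\N^i_t\}$ have energy at most $\Lambda$. By \eqref{e:semi}, each function $t\mapsto\int\psi^2e_i\,dV-C_\psi t$ is nonincreasing. Helly's theorem gives a subsequence with $e_i(\cdot,t)\,dV\rightharpoonup\mu_t$ for every $t\in[-1,0)$. The left limit $\mu_{t-}$ exists for all $t\in(-1,0]$, and equals $\mu_t$ except at countably many times. We may also assume that $|\dot\N^i|^2\,dV\,dt\rightharpoonup\eta$ on $M\times(-1,0)$. By \eqref{e:growth}, $\eta$ has finite mass near $K$.

Define $\Phi_z(R;\mu)$ by using $\mu_t$ in place of $e\,dV$, and set
\[
\Theta(z)=\lim_{R\to0}\Phi_z(R;\mu),\qquad\Sigma=\{z\in M\times(-1,0]:\Theta(z)>0\}.
\]
The limit exists by \eqref{e:mono}. By Theorem \ref{t:eps}, $\Sigma$ is closed, $\Theta\geq\epsilon_0$ on $\Sigma\cap K$, and the curvatures and their derivatives are locally uniformly bounded away from $\Sigma$, up to $t=0$. There a further subsequence converges, locally modulo gauge, to a smooth limit $\N_t^\infty$ \cite{KS,U1,W2}. In particular $\mu_{t-}=\frac12|F_{\N^\infty_t}|^2\,dV$ on $M\setminus\Sigma_t$. This is the subsequence in Theorem \ref{t:identity}.

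\subsection{Blowup constructions}

Work in normal coordinates about $x_0$. If $A$ is the connection form of a solution and $z_1=(x_1,t_1)$, its \emph{$(z_1,\rho)$-blowup} has connection form $\rho A(x_1+\rho x,t_1+\rho^2t)$. It solves the flow for the rescaled metric.

\begin{defn}
Let $z_0=(x_0,t_0)$, and let $\VV\subset T_{x_0}M$ be an $m$-plane. A \emph{bubble} at $z_0$ is a nonflat Yang-Mills connection $\BB$ on $S^4=\VV^\perp\cup\{\infty\}$, together with points $z_i\to z_0$ and scales $\rho_i\to0$, having the following property. For some finite set $S\subset\VV^\perp$, a subsequence of the $(z_i,\rho_i)$-blowups of $\N^i_t$ converges on $(\VV^\perp\setminus S)\times\VV\times(-\infty,0]$, locally smoothly modulo gauge, to the time independent pullback of $\BB$.

Several bubbles are \emph{distinct} if they arise along one subsequence, their centers lie for each $i$ in one slice $(x_i+\VV^\perp)\times\{t_i\}$, and any two of them satisfy
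\[
\frac{\rho_i}{\rho_i'}+\frac{\rho_i'}{\rho_i}+\frac{\varrho(z_i,z_i')}{\rho_i}\to\infty.
\]
\end{defn}

\section{Curvature estimates}

In this section we prove Theorem \ref{t:hessian}. The central step is the weighted estimate of Proposition \ref{p:hardy}. Throughout we fix a solution with energy at most $\Lambda$, a point $z_0=(x_0,t_0)\in K$ and a small radius $R$, and we set
\[
u=(R^{-4}+|F|^2)^{1/2}.
\]

\subsection{The Bochner formula}

\begin{lemma}\label{l:kato}
Wherever $F\neq0$ one has
$|\N F|^2\leq C\big(|\N F|^2-|d|F||^2\big)+2|D^*F|^2$.
\end{lemma}

\begin{proof}
Let $\hat F=F/|F|$ and $\xi=d|F|$. Then $\N F=\xi\otimes\hat F+H$ is an orthogonal decomposition, so $|H|^2=|\N F|^2-|\xi|^2$. The Bianchi identity gives $|\xi\wedge\hat F|\leq C|H|$, and taking a trace gives $|\xi\hook\hat F|\leq|D^*F|+C|H|$. Since $|\xi|^2=|\xi\wedge\hat F|^2+|\xi\hook\hat F|^2$, the claim follows.
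\end{proof}

\begin{prop}\label{p:bochner}
One has $\displaystyle\int_{P_{2R}(z_0)}\Big(\frac{|\N F|^2}u+u^2\Big)\,dV\,dt\leq CR^{n-2}$.
\end{prop}

\begin{proof}
The Weitzenb\"ock formula gives $(\partial_t-\Delta)e\leq-|\N F|^2+C|F|^3+C|F|^2$. Since $u\geq R^{-2}\geq1$,
\[
u(\partial_t-\Delta)u\leq-|\N F|^2+|du|^2+Cu^3.
\]
We have $|du|\leq|d|F||$ where $F\neq0$, and $du=0$ elsewhere. Lemma \ref{l:kato} therefore yields
\[
(\partial_t-\Delta)u+c\,\frac{|\N F|^2}u\leq Cu^2+CR^2|\dot\N|^2.
\]
Take a cutoff $\chi$ which equals $1$ on $P_{2R}(z_0)$, vanishes near the parabolic boundary of $P_{4R}(z_0)$, and satisfies $|\partial_t\chi|+|\Delta\chi|\leq CR^{-2}\leq Cu$. Multiply by $\chi$ and integrate up to any negative time. The final boundary term has a favorable sign, so
\[
\int_{P_{2R}(z_0)}\frac{|\N F|^2}u\leq C\int_{P_{4R}(z_0)}\big(u^2+R^2|\dot\N|^2\big).
\]
By \eqref{e:growth} the right side is at most $CR^{n-2}$.
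\end{proof}

\subsection{The regularity scale}

Define
\[
\rr(z)=\min\Big\{R,\ \inf_{z'}\max\big\{\varrho(z,z'),|F(z')|^{-1/2}\big\}\Big\}.
\]
This function is positive for $t<0$ and is $1$-Lipschitz with respect to $\varrho$. Also $|F|\leq\rr(z)^{-2}$ on $P_{\rr(z)}(z)$.

\begin{lemma}\label{l:volume}
For every ball $B_s$ with $s\leq4R$ and every time $t$, one has $\int_{B_s}\rr(x,t)^{-3}\,dV\leq Cs^{n-3}$.
\end{lemma}

\begin{proof}
We claim that for $0<\sigma\leq s$,
\[
\Vol\{x\in B_s:\rr(x,t)<\sigma\}\leq C\sigma^4s^m.
\]
This is trivial unless $\sigma/s$ is small, and then $\sigma<R$. If $\rr(x,t)<\sigma$, Theorem \ref{t:eps} forces $\Phi_{(x,t)}(\sigma/\delta_0)\geq\epsilon_0$. Hence, for a uniform $L$, the ball $B_{L\sigma}(x)$ carries energy at least $c\sigma^m$ at time $t-\sigma^2/\delta_0^2$. A maximal disjoint family of such balls lies in $B_{2s}$, so by \eqref{e:growth} it has at most $C(s/\sigma)^m$ members. Their doubles cover the set in question, which proves the claim. Summing over $\sigma=2^{-j}s$ gives the lemma.
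\end{proof}

We will use the Fefferman-Phong inequality \cite{CF,Fefferman}. It states that if $1<p\leq n/2$, and $q\geq0$ satisfies $\int_{B_s}q^p\leq A s^{n-2p}$ for all balls in $\R^n$, then
\[
\int qf^2\leq C(n,p)A^{1/p}\int|df|^2\qquad\text{for all }f\in C^\infty_c(\R^n).
\]

\begin{prop}\label{p:hardy}
One has $\displaystyle\int_{P_R(z_0)}\rr^{-2}|F|\,dV\,dt\leq CR^{n-2}$.
\end{prop}

\begin{proof}
Fix $t$ and work in normal coordinates. Let $q=\rr(\cdot,t)^{-2}$ on $B_{2R}(x_0)$ and $q=0$ elsewhere. By Lemma \ref{l:volume}, $q$ satisfies the Fefferman-Phong hypothesis with $p=3/2$ and a uniform $A$. Take $f=\chi u^{1/2}$, where $\chi$ is a cutoff for $B_R\subset B_{2R}$. Since $|du|\leq|\N F|$ and $R^{-2}\leq u$, we obtain
\[
\int_{B_R(x_0)}\rr^{-2}u\,dV\leq C\int_{B_{2R}(x_0)}\Big(\frac{|\N F|^2}u+u^2\Big)\,dV.
\]
Now integrate in $t$ and apply Proposition \ref{p:bochner}.
\end{proof}

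\begin{proof}[Proof of Theorem \ref{t:hessian}]
Young's inequality gives $|\N F|^{4/3}\leq|\N F|^2/u+u^2$, so the gradient term is controlled by Proposition \ref{p:bochner}. For the Hessian, apply \eqref{e:deriv} at each $z\in P_{R/2}(z_0)$ with $\rho=\rr(z)/2$. If $z'\in P_\rho(z)$, then $z'\in P_R(z_0)$, $\frac12\rr(z)\leq\rr(z')\leq\frac32\rr(z)$, and $z\in P_{\rr(z')}(z')$. Fubini's theorem gives
\[
\int_{P_{R/2}(z_0)}|\N^2F|\leq C\int_{P_R(z_0)}\rr(z')^{-n-4}\,\Vol\big(P_{\rr(z')}(z')\big)\,|F|(z')\,dz'\leq C\int_{P_R(z_0)}\rr^{-2}|F|.
\]
Proposition \ref{p:hardy} finishes the proof.
\end{proof}

\section{Tangent measures and stratification}

In this section we show that outside a set of dimension $n-5$, every point of $\Sigma_t$ has a tangent measure which is a static plane. The argument is a version of Almgren's stratification, cf.\ \cite{KS,White}. We then prove Theorem \ref{t:identity} (1).

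\subsection{Setup}

Fix $z_0=(x_0,t_0)\in\Sigma$ and put $\Theta_0=\Theta(z_0)$. Given $R_j\to0$, define measures on $T_{x_0}M=\R^n$ by
\[
\mu^{(j)}_t(\Omega)=R_j^{-m}\mu_{t_0+R_j^2t}\big(\exp_{x_0}(R_j\Omega)\big),\qquad t<0.
\]
By \eqref{e:semi}, \eqref{e:growth} and Helly's theorem, a subsequence converges for every $t<0$. We call the limit $\mu^*_t$ a \emph{tangent measure}.

Choose $i(j)\to\infty$ so fast that the energy measures of the $(z_0,R_j)$-blowups of $\N^{i(j)}_t$ converge to $\mu_t^*$ at all rational times and at the countably many times where $\mu^*_t$ is discontinuous. By \eqref{e:semi} they then converge for all $t<0$. We call these blowups an \emph{approximating sequence} and denote them by $\N^j_t$. They solve the flow for metrics which converge smoothly to the Euclidean one.

For $z=(x,t)\in\R^{n+1}$ and $R^2>t$, let $\Phi^*_z(R)$ be the Euclidean entropy of $\mu^*$, with no cutoff. Then $\Phi_0^*\equiv\Theta_0$. By \eqref{e:mono} each $\Phi_z^*$ is nondecreasing, and by \eqref{e:growth} its limit as $R\to\infty$ does not depend on $z$. Therefore
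\begin{equation}\label{e:entropy}
\Phi^*_z(R)\leq\Theta_0\qquad\text{for all }z\text{ and }R.
\end{equation}

\begin{defn}
A tangent measure is \emph{planar} if there are linearly independent vectors $\xi_1,\dots,\xi_m$ with $\Phi^*_{(\xi_a,0)}\equiv\Theta_0$. Let $\mathcal Z_t$ be the set of $x\in\Sigma_t$ such that no tangent measure at $(x,t)$ is planar.
\end{defn}

\subsection{Stratification}

\begin{lemma}\label{l:planar}
Let $\mu^*$ be planar, and let $\VV$ be the span of the $\xi_a$. Then $\mu_t^*=\Theta_0\HH^m\res\VV$ for all $t<0$. Moreover, along an approximating sequence,
\begin{equation}\label{e:b}
b_j:=|\dot\N^j|^2+\sum_a|\xi_a\hook F^j|^2\to0\quad\text{in }L^1_{loc}(\R^n\times(-\infty,0)).
\end{equation}
\end{lemma}

\begin{proof}
For $\xi=0,\xi_1,\dots,\xi_m$, the constancy of $\Phi^*_{(\xi,0)}$ and \eqref{e:mono} give
\begin{equation}\label{e:soliton}
2t\,\dot\N^j+(x-\xi)\hook F^j\to0\quad\text{in }L^2_{loc}.
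\end{equation}
Subtracting, we find $\xi_a\hook F^j\to0$ in $L^2_{loc}$. Since $F^j$ and $\dot\N^j$ are bounded in $L^2_{loc}$, the second identity in \eqref{e:ident} shows that $\mu_t^*\,dt$ is invariant under translation along $\VV$.

Thus for almost every $t$ we have $\mu_t^*=\bar\mu_t\times\HH^m$, where $\bar\mu_t$ is a measure on $\VV^\perp$. By \eqref{e:entropy},
\[
\int e^{-|y|^2/4R^2}\,d\bar\mu_t(y)=\Phi^*_{(0,t+R^2)}(R)\leq\Theta_0
\]
for all $R$, with equality when $R^2=-t$. The left side is strictly increasing in $R$ unless $\bar\mu_t$ is supported at the origin. Hence $\mu_t^*=\Theta_0\HH^m\res\VV$ for almost every $t$, and by \eqref{e:semi} for every $t<0$.

Finally, let $y$ be the $\VV^\perp$ component of $x$. We now know that $|y||F^j|\to0$ in $L^2_{loc}$, so $x\hook F^j\to0$. Then \eqref{e:soliton} gives $\dot\N^j\to0$.
\end{proof}

\begin{prop}\label{p:dim}
The set $\mathcal Z_t$ is empty if $m=0$, and otherwise has Hausdorff dimension at most $m-1$.
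\end{prop}

\begin{proof}
If $m=0$, every tangent measure is planar. Let $m\geq1$ and fix $\epsilon\in(0,\frac12)$. We claim that each $x_0\in\mathcal Z_t$ admits $\delta>0$ such that for all $R<\delta$ the set
\[
\{x\in B_R(x_0):\Theta(x,t)>\Theta(x_0,t)-\delta\}
\]
lies, in normal coordinates, within $\epsilon R$ of some $(m-1)$-plane through $x_0$.

If not, the assertion fails for $\delta=1/j$ and some $R_j<1/j$. We can then choose points $x_j^1,\dots,x_j^m$ in the corresponding set, each at distance at least $\epsilon R_j$ from the span of its predecessors. Along a subsequence the vectors $x_j^a/R_j$ converge to linearly independent $\xi_a$, and $\mu^{(j)}\to\mu^*$. By \eqref{e:mono},
\[
\Phi_{(x_j^a,t)}(RR_j;\mu)\geq\Theta(x_0,t)-1/j-CRR_j.
\]
Passing to the limit and using \eqref{e:entropy}, we find that $\mu^*$ is planar. This contradiction proves the claim.

Now $\mathcal Z_t$ is a countable union of precompact sets $Z$, on each of which a single $\delta$ works and $\Theta(\cdot,t)$ oscillates by less than $\delta$. For $x\in Z$ and small $R$, the set $Z\cap B_R(x)$ is covered by $C(n)\epsilon^{1-m}$ balls of radius $\epsilon R$ centered in $Z$. Iterating gives $\dim Z\leq m-1+\log C(n)/\log(1/\epsilon)$. The same bound then holds for $\mathcal Z_t$, and we let $\epsilon\to0$.
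\end{proof}

\subsection{The defect measure}

The use of the Laplace transform and Preiss's theorem below follows \cite{W2}.

\begin{proof}[Proof of Theorem \ref{t:identity} (1)]
Fix $t_0$. For compact $K'\subset M$ we have $\eta(K'\times[t_0-\delta,t_0))\to0$ as $\delta\to0$. The Vitali covering lemma therefore shows that for $\HH^m$-almost every $x_0$,
\begin{equation}\label{e:eta}
R^{-m}\eta\big(B_R(x_0)\times[t_0-R^2,t_0)\big)\to0\quad\text{as }R\to0.
\end{equation}
Take such a point $x_0\in\Sigma_{t_0}$ and any sequence $R_j\to0$. Along a subsequence $\mu^{(j)}\to\mu^*$, and the rescalings $\mu^{(j)}_{0-}$ of $\mu_{t_0-}$ converge to a measure $\mu'$. For $\psi\in C^1_c(\R^n)$ and $t<t'<0$, \eqref{e:ident} and \eqref{e:growth} give
\[
|\mu_t^{(j)}(\psi)-\mu^{(j)}_{t'}(\psi)|\leq C(a_j+a_j^{1/2}).
\]
Here $a_j$ is the quantity in \eqref{e:eta} at $R=LR_j$, and $C,L$ depend on $\psi$ and $t$ but not on $t'$ or $j$. Letting $t'\to0$ and then $j\to\infty$ shows that $\mu'=\mu_t^*$ for every $t<0$. Hence
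\[
\int e^{-|x|^2/4R^2}\,d\mu'=\Theta_0(4\pi R^2)^{m/2}\qquad\text{for all }R>0.
\]
By uniqueness of the Laplace transform, $\mu'(B_s)=\Theta_0\omega_ms^m$ for all $s>0$, where $\omega_m$ is the volume of the unit $m$-ball. Since the sequence $R_j$ was arbitrary, the $m$-density of $\mu_{t_0-}$ at $x_0$ exists and equals $\Theta_0$.

Let $\nu=\mu_{t_0-}\res\Sigma_{t_0}$. The measure $\mu_{t_0-}-\nu$ has density zero at $\HH^m$-almost every point of $\Sigma_{t_0}$ \cite[\S3]{Simon}. At almost every such point, then, $\nu$ has density $\Theta\geq\epsilon_0$. Together with \eqref{e:growth}, this shows that $\nu$ and $\HH^m\res\Sigma_{t_0}$ have the same null sets. By Preiss's theorem \cite{Preiss}, a Radon measure whose $m$-density exists and is positive and finite almost everywhere equals that density times $\HH^m$ restricted to a rectifiable set. Applying this to $\nu$ proves the claim.
\end{proof}

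\section{The energy identity}\label{s:identity}

In this section we prove Theorem \ref{t:identity} (2). By Proposition \ref{p:dim} it suffices to consider a point $z_0$ which has a planar tangent measure. Let $\N^j_t$ be an approximating sequence, and write points of $\R^n$ as $(y,w)\in\VV^\perp\times\VV=\R^4\times\R^m$. Let $\rr_j$ be the regularity scale of $\N^j_t$, truncated at $4$ in the rescaled units. Proposition \ref{p:hardy} gives
\begin{equation}\label{e:hardyj}
\int_{P_4(0)}\rr_j^{-2}|F^j|\,dV\,dt\leq C.
\end{equation}

We first select good four-dimensional slices, using Allard's strong constancy lemma \cite{Allard} in the following form. Let $\psi_j\geq0$ be smooth functions on a Euclidean domain which are bounded in $L^1$ and converge weakly to a constant. If $d\psi_j=f_j+\divg\Xi_j$ with $f_j,\Xi_j\to0$ in $L^1$, then the convergence holds in $L^1_{loc}$.

\begin{lemma}
There are points $(w_j,t_j)$ in a compact subset of $Q=B_1^m\times(-2,-1)$ such that, on the slices $\R^4\times\{(w_j,t_j)\}$,
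\begin{equation}\label{e:slice}
\int_{B_1^4}e_j\,dy\to\Theta_0,\qquad\int_{B_2^4}e_j\,dy\to\Theta_0,\qquad\int_{B^4_1}\rr_j^{-2}|F^j|\,dy\leq C,
\end{equation}
and such that, for some $c>0$,
\begin{equation}\label{e:maximal}
\sup_{0<\rho<c}\rho^{-m-2}\int_{B_3^4\times B^m_\rho(w_j)\times(t_j-\rho^2,t_j+\rho^2)}b_j\to0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(y)$ be a cutoff for $B_2^4\subset B_3^4$, and set $\psi_j(w,t)=\int\chi e_j\,dy$. By Lemma \ref{l:planar}, $\psi_j\to\Theta_0$ weakly, and $\int_{B_3^4\setminus B_1^4}e_j\,dy\to0$ in $L^1(Q)$. By \eqref{e:b}, the quantities $|\dot\N^j|^2$, $J$ and $\mathcal T(\cdot,\xi_a)$ tend to zero in $L^1_{loc}$. So do the products of $e_j$ with the Christoffel symbols of the rescaled metrics.

Integrating \eqref{e:ident} against $\chi\,dy$ therefore expresses the full $(w,t)$-gradient of $\psi_j$ in the form required by Allard's lemma. Thus the first two limits in \eqref{e:slice} hold in measure on $Q$. By \eqref{e:b} and the weak $L^1$ estimate for the parabolic maximal function, \eqref{e:maximal} holds in measure on a fixed compact subset of $Q$ of positive measure. By \eqref{e:hardyj} and Chebyshev's inequality, the last bound in \eqref{e:slice} holds on at least half of that subset. Hence the points can be chosen.
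\end{proof}

From now on all functions of $y$ are evaluated on these slices. For $\delta>0$ put
\[
\Omega_j^\delta=\{y\in B_1^4:\rr_j(y)^2|F^j|(y)\geq\delta\}.
\]
The last bound in \eqref{e:slice} shows that little energy lies outside this set:
\begin{equation}\label{e:neck}
\int_{B_1^4\setminus\Omega_j^\delta}e_j\,dy\leq\delta\int_{B_1^4}\rr_j^{-2}|F^j|\,dy\leq C\delta.
\end{equation}
It remains to see that $\Omega^\delta_j$ is covered by bubbles.

\begin{lemma}\label{l:bubble}
Let $y_j\in\Omega_j^\delta$ and $\rho_j=\rr_j(y_j)$. Then $\rho_j\to0$, and along a subsequence the $((y_j,w_j,t_j),\rho_j)$-blowups converge to a bubble $\BB$. Its exceptional set $S$ may be taken to be the zero set of
\[
\rr_\infty(y)=\lim_j\rho_j^{-1}\rr_j(y_j+\rho_jy).
\]
\end{lemma}

\begin{proof}
Suppose $\rho_j\geq c$ along a subsequence. Then \eqref{e:deriv} gives a uniform positive lower bound for $|F^j|$ on parabolic balls of fixed size. This is impossible, because $\mu^*_t$ is supported on $\VV$. So $\rho_j\to0$. The functions defining $\rr_\infty$ are uniformly Lipschitz and equal $1$ at the origin, so they subconverge locally uniformly.

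By \eqref{e:maximal}, along the new blowups both $\dot\N$ and $\xi_a\hook F$ tend to zero in $L^2_{loc}(\R^{n+1})$. By \eqref{e:ident} their energy measures subconverge, at every time, to one measure $\bar\mu\times\HH^m$. By \eqref{e:growth}, $\bar\mu(\R^4)<\infty$. Let $S$ be the set of atoms of $\bar\mu$.

If $\bar\mu(\{y\})<\epsilon_0$, then the entropy centered at any point of $\{y\}\times\VV\times\R$ is eventually below $\epsilon_0$ at some small fixed scale. By Theorem \ref{t:eps} the curvatures are bounded near that point, so $y\notin S$ and $\rr_\infty(y)>0$. Conversely, $\rr_\infty(y)>0$ excludes an atom at $y$. Thus $S$ is finite and is the zero set of $\rr_\infty$.

Away from $S$, \eqref{e:deriv} and Uhlenbeck's compactness theorem \cite{U1} give a smooth limit with $\dot\N=0$ and $\xi_a\hook F=0$. It is the pullback of a Yang-Mills connection of finite energy on $\R^4\setminus S$, which extends to $S^4$ by the removable singularity theorem \cite{U2}. It is not flat, since its curvature has norm at least $\delta$ at the origin.
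\end{proof}

\begin{proof}[Proof of Theorem \ref{t:identity} (2)]
Consider distinct bubbles $\BB_1,\dots,\BB_N$ given by Lemma \ref{l:bubble}, possibly for different values of $\delta$. Denote their data by $y_j^k,\rho_j^k,S_k,\rr^k_\infty$. Let $K_k\subset\R^4\setminus S_k$ be compact. On $y_j^k+\rho_j^kK_k$ the function $\rr_j$ is comparable to $\rho_j^k$. If two of these sets met for infinitely many $j$, their scales would be comparable and their centers at bounded rescaled distance, contrary to distinctness. So they are eventually disjoint subsets of $B_2^4$. Letting the $K_k$ exhaust $\R^4\setminus S_k$, we obtain from \eqref{e:slice} that
\[
\sum_k\YM(\BB_k)\leq\Theta_0.
\]
The energy of a nonflat Yang-Mills connection on $\R^4$ has a positive lower bound, by $\epsilon$-regularity at large scales. After passing to subsequences finitely many times, we may therefore assume that the family $\BB_1,\dots,\BB_N$ cannot be enlarged along any subsequence.

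Fix $\delta>0$. We claim that there is $L$ such that, for large $j$, every $y\in\Omega_j^\delta$ satisfies
\[
|y-y_j^k|\leq L\rho_j^k\quad\text{and}\quad\rr_j(y)\geq\rho_j^k/L\qquad\text{for some }k.
\]
Otherwise, along a subsequence there are points $y_j\in\Omega^\delta_j$ violating this with $L=L_j\to\infty$. Lemma \ref{l:bubble} then produces a bubble distinct from all the $\BB_k$, contradicting maximality.

So for large $j$ the set $\Omega_j^\delta$ is covered by the sets $y_j^k+\rho_j^kK_k$, where $K_k=\{|y|\leq L,\ \rr^k_\infty\geq1/(2L)\}$. The convergence on $K_k$ is smooth, and so \eqref{e:slice} and \eqref{e:neck} give
\[
\Theta_0\leq\sum_k\YM(\BB_k)+C\delta.
\]
Now let $\delta\to0$. Since blowups of $\N^j_t$ are blowups of the original sequence, the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:loss}]
If $T<\infty$, rescale and translate the time interval to $[-1,0)$, and apply Theorem \ref{t:identity} to the constant sequence. If $T=\infty$, apply it to $\N_{t_i+t}$. In both cases $\mu_{0-}(M)=\lim_{t\to T}\YM(\N_t)$ and $\HH^{n-4}(\mathcal Z_0)=0$.
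\end{proof}

\section{Concentration in finite time}

In this section we prove Theorem \ref{t:example}. It is enough to work on $\R^5=\{(y,w)\}$, with $y\in\R^4$ and $w\in\R$. We impose a symmetry which reduces the flow to a system in $r=|y|$, $w$ and $t$, and write down an explicit approximate solution. We then correct it by solving a Cauchy problem in the variable $r$, starting from the axis.

\subsection{Equivariant reduction}

Identify $\R^4$ with the quaternions and $\mathfrak{su}(2)$ with the imaginary quaternions. We take $\qi,\mathbf j,\mathbf k$ orthonormal, which only fixes the normalization of the energy. Put $\vartheta=r\partial_r$ and $\LL=\partial_t-\partial_w^2$. For real functions $h,\phi_1,\phi_2,\beta,\Gamma$ of $(r,w,t)$, with $\phi=\phi_1+\qi\phi_2$, consider the system
\begin{subequations}\label{e:sys}
\begin{align}
\vartheta^2h&=4(h-3|\phi|^2+2|\phi|^2h)+r^2\LL h,\label{e:h}\\
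\vartheta^2\phi&=4\phi(|\phi|^2+1-3h+h^2+\beta^2)+2\qi\Gamma\phi-4\qi\beta\,r\phi_w+r^2\LL\phi,\label{e:phi}\\
\vartheta^2\beta&=(1+8|\phi|^2)\beta+4\im(\bar\phi\,r\phi_w)-r\Gamma_w+r^2\LL\beta,\label{e:beta}\\
\vartheta\Gamma&=2\Gamma+4\im(\bar\phi\,\vartheta\phi).\label{e:Gamma}
\end{align}
\end{subequations}

\begin{lemma}\label{l:reduction}
Consider a real analytic solution of \eqref{e:sys}, for $|r|<r_2$ and $(w,t)$ in a rectangle. Suppose that $\beta$ is odd in $r$, that the other functions are even, and that
\begin{equation}\label{e:axis}
\phi_1-1=O(r^2),\qquad\beta=O(r^3),\qquad h-\phi_1,\ \phi_2,\ \Gamma=O(r^4).
\end{equation}
Then there is a smooth solution to Yang-Mills flow on the trivial $SU(2)$ bundle over the corresponding region, with
\begin{equation}\label{e:curv}
\begin{split}
r^4|F|^2={}&(\vartheta\beta-\beta)^2+(\vartheta h)^2+(rh_w)^2+2|\vartheta\phi|^2+2|r\phi_w+2\qi\beta\phi|^2\\
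&+4(|\phi|^2-h)^2+8|\phi|^2(1-h)^2.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat y=y/r$ and $\sigma=\hat y^{-1}d\hat y=\sigma_1\qi+\sigma_2\mathbf j+\sigma_3\mathbf k$. Then $|\sigma_a|=1/r$, and $d\sigma_1=-2\sigma_2\wedge\sigma_3$ together with its cyclic permutations. Consider
\[
A=h\sigma_1\qi+\phi(\sigma_2\mathbf j+\sigma_3\mathbf k)+\qi a,\qquad a=a_1\,dr+b\,dw.
\]
These are exactly the connection forms which are invariant under left multiplication of $y$ by unit quaternions, and under $y\mapsto ye^{\qi\chi}$ combined with conjugation by $e^{\qi\chi}$. Hence $D^*F$ has the same form, and it can be computed by varying $h,\phi,a$ in the energy. With $D\phi=d\phi+2\qi a\phi$, the formula $F=dA+A\wedge A$ gives
\[
|F|^2=|da|^2+r^{-2}\big(|dh|^2+2|D\phi|^2\big)+4r^{-4}\big((|\phi|^2-h)^2+2|\phi|^2(1-h)^2\big).
\]
A variation has squared norm $|\delta a|^2+r^{-2}(\delta h^2+2|\delta\phi|^2)$, and the volume element is a multiple of $r^3\,dr\,dw$. When $a_1=0$, the equation $\partial_tA-D_A(\qi b_0)=-D^*F$ therefore consists of \eqref{e:h} together with
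\begin{align*}
\phi_t+2\qi b_0\phi&=r^{-2}\vartheta^2\phi+D_w^2\phi-4r^{-2}\phi(|\phi|^2+1-3h+h^2),\\
b_t-\partial_wb_0&=b_{rr}+3r^{-1}b_r-4r^{-2}\im(\bar\phi D_w\phi),\\
\partial_rb_0&=b_{rw}+4r^{-2}\im(\bar\phi\phi_r).
\end{align*}
The substitution $\beta=rb$, $\Gamma=r^2(b_0-b_w)$ gives \eqref{e:sys} and \eqref{e:curv}.

It remains to check smoothness at $r=0$. The gauge transformation $\hat y$ takes $\mathbf A=A+\qi b_0\,dt$ to $\hat y(\mathbf A-\sigma)\hat y^{-1}$, where
\[
\mathbf A-\sigma=(\phi_1-1)\sigma+(h-\phi_1)\sigma_1\qi+\phi_2(\qi\sigma+\sigma_1)+\qi(b\,dw+b_0\,dt).
\]
Each of $r^2\hat y\sigma\hat y^{-1}$, $r^2\hat y\qi\hat y^{-1}$ and $r^2\sigma_1$ is polynomial in $y$. By parity and \eqref{e:axis}, the transformed form is smooth across the axis. A further smooth gauge transformation, found by integrating in $t$, removes its $dt$ component.
\end{proof}

Set $u=(h,\phi_1,\phi_2,\beta)$ and $X=(u,\vartheta u,ru_w,\Gamma)\in\R^{13}$. Since $\vartheta(ru_w)=ru_w+r\partial_w(\vartheta u)$, the system \eqref{e:sys} takes the first order form
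\begin{equation}\label{e:first}
\vartheta X=\FF(X)+rM_1X_w+r^2M_2X_t.
\end{equation}
Here $\FF$ is a real polynomial map with $\FF(0)=0$, whose first block is linear. The constant matrix $M_1$ has no entries in the rows or columns of the first block, and $M_2$ copies the first block into the second. We extend \eqref{e:first} holomorphically to $X\in\C^{13}$.

The map $\FF$ also vanishes at the point $X_-$ where $h=\phi_1=1$ and all other entries are zero. Put $A_-=D\FF(X_-)$ and $A_+=D\FF(0)$. From \eqref{e:sys} one reads off
\begin{equation}\label{e:spec}
\operatorname{spec}A_+=\{\pm1,\pm2\},\qquad\operatorname{spec}A_-=\{0,1,\pm2,\pm3,\pm4\}.
\end{equation}
For $A_-$, the pair $(h,\phi_1)$ contributes $\pm2,\pm4$, the pair $(\phi_2,\Gamma)$ contributes $0,-2,4$, the function $\beta$ contributes $\pm3$, and the third block contributes $1$.

\subsection{The approximate solution}

Let $\tau=-t$, and define
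\[
\lambda=\tau^{-1/2}e^{(w^2-1)/4\tau},\qquad\theta=\frac w{2\tau},\qquad p=\frac{\lambda_w}\lambda=\frac w{2\tau},\qquad k=\theta_w=\frac1{2\tau}.
\]
Then $\lambda e^{\qi\theta}=\tau^{-1/2}e^{(w+\qi)^2/4\tau}$ solves the heat equation. It has no zeros for $t<0$, and it tends to zero as $t\to0$ whenever $|w|<1$. Put
\[
s=\frac r\lambda,\qquad\xi=s^2,\qquad W=\frac1{1+\xi},\qquad U=1-W.
\]
The basic instanton of scale $\lambda$ corresponds to $h=\phi=W$. Let $X^0(s)$ be the vector with $u=(W,W,0,0)$, second block $\vartheta u$, and all other entries zero. It solves $\vartheta X^0=\FF(X^0)$. Define
\[
Y_1=\frac W{U^2}\int_0^\xi U^3\,d\xi,\qquad Y_2=W\int_0^\xi U\,d\xi.
\]
Given a function $c_*(w,t)$, let $X^a$ be the vector associated with
\begin{equation}\label{e:approx}
\begin{gathered}
h=W+f_1+\tfrac23f_2,\qquad\phi_1=W+f_1-\tfrac13f_2,\qquad\phi_2=\lambda^2kpY_2,\\
\beta=rkU,\qquad\Gamma=2r^2kp(1-W^2),
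\end{gathered}
\end{equation}
where
\[
f_1=\tfrac16\lambda^2(3p^2-k^2)U+c_*U^2,\qquad f_2=\lambda^2k^2Y_1.
\]

We allow $w$ and $\tau$ to be complex, with $\re\tau>0$, and we let $v=\log s$ range over
\[
\cS_\infty=\{\re v<-1\}\cup\{|\im v|<\max(1,\re v)\}.
\]
This domain stays away from the poles $v\in i\pi(\frac12+\mathbb Z)$. On it, $W$ and its $v$-derivatives are $O((1+|s|^2)^{-1})$, while $Y_1,Y_2$ and their $v$-derivatives are $O(\min(1,|s|^4))$.

\begin{lemma}\label{l:approx}
One can choose $c_*$, a real polynomial in $w,\tau^{-1},\lambda^2$ divisible by $\lambda^4$, so that the error $\mathcal E=\FF(X^a)+rM_1X^a_w+r^2M_2X^a_t-\vartheta X^a$ satisfies
\[
|\mathcal E|\leq C|\tau|^{-C}|\lambda|^3\min(|s|^5,|s|),\qquad\text{and}\qquad|X^a-X^0|\leq C|\tau|^{-C}|r|,
\]
whenever $v\in\cS_\infty$ and $|w|,|\tau|,|\lambda|,|r|\leq1$.
\end{lemma}

\begin{proof}
In this proof $O(\cdot)$ allows factors $C|\tau|^{-C}$. The second estimate is immediate from \eqref{e:approx}. For the first, begin with $c_*=0$ and write $\DD=\vartheta/2$. Direct differentiation gives
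\[
\DD U=UW,\qquad r^2W=\lambda^2U,\qquad W_w=2pUW,\qquad r^2\LL W=\lambda^2U^2\big(p^2(6-8U)-2k^2\big).
\]
Expand \eqref{e:h} and \eqref{e:phi} in powers of $\lambda$ at fixed $s$. The terms of order zero cancel. The terms of order $\lambda^2$ cancel if and only if
\begin{align*}
(\DD^2-1+6UW)f_1&=\tfrac14r^2\LL W+\tfrac23\beta^2W=\tfrac16\lambda^2(3p^2-k^2)(3U^2-4U^3),\\
(\DD^2-1-3W)f_2&=-\beta^2W=-\lambda^2k^2U^3,\\
(\DD^2-U(1-2W))\phi_2&=\tfrac12\Gamma W-\beta\,rW_w=\lambda^2kp\,U^2(3W-1).
\end{align*}
The first equation holds because $(\DD^2-1+6UW)U=3U^2-4U^3$. For the second, $Y_0=W/U^2$ is a homogeneous solution, and we apply $\DD$ to the identity $Y_0\DD Y_1-Y_1\DD Y_0=W$. For the third, $W$ is a homogeneous solution, and we apply $\DD$ to
\begin{equation}\label{e:wronskian}
W\DD Y_2-Y_2\DD W=WU^2.
\end{equation}
The remaining terms in \eqref{e:h} and \eqref{e:phi} are $O(|\lambda|^4+|\lambda r|^2)$.

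Next, $\vartheta\Gamma-2\Gamma=8\lambda^2kpWU^2$, so by \eqref{e:wronskian} the error in \eqref{e:Gamma} is $O(|\lambda|^4)$. In \eqref{e:beta} we have $\vartheta^2\beta=(1+8W^2)\beta$. Since $k_t=2kp_w$, we also have
\[
-r\Gamma_w+r^2\LL\beta=r^3\big(2(kpW^2)_w-\LL(kW)\big)=O(|\lambda^2r|).
\]
The other terms in \eqref{e:beta} are $O(|\lambda^2r|)$ as well. Altogether $\mathcal E=O(|\lambda|^3(1+|s|))$.

Now consider the Taylor expansion at $s=0$. The functions \eqref{e:approx} satisfy \eqref{e:axis} and have the parities of Lemma \ref{l:reduction}. It follows that the error in \eqref{e:beta} vanishes to order $5$, and the error in \eqref{e:h} to order $4$. Modulo $s^6$, the difference of \eqref{e:h} and the real part of \eqref{e:phi} reads $\vartheta^2f_2=16f_2$, which holds modulo $s^6$. The leading terms of $\phi_2$ and $\Gamma$ are $\frac12\lambda^2kps^4$ and $4\lambda^2kps^4$. Hence \eqref{e:Gamma} and the imaginary part of \eqref{e:phi} also hold modulo $s^6$.

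Thus the only error below order $5$ is a common multiple of $s^4$ in \eqref{e:h} and in the real part of \eqref{e:phi}. Its coefficient is a real polynomial in $w,\tau^{-1},\lambda^2$, and it is divisible by $\lambda^4$ by the cancellations above. The term $c_*U^2$ changes this coefficient by $(4-16)c_*$, so we can choose $c_*$ to remove it. The bound on $\mathcal E$ is unaffected, and the Schwarz lemma on $|s|<e^{-1}$ completes the proof.
\end{proof}

\subsection{A Cauchy-Kovalevskaya lemma}

We need a version of the Cauchy-Kovalevskaya theorem with varying norms. The proof is the usual weighted contraction argument, cf.\ \cite{Caflisch}.

Let $\cS\subset\C$ be a simply connected domain. Suppose each $v\in\cS$ is the endpoint of a path $\gamma_v$ in $\cS$, depending continuously on $v$, and that $\gamma_{v'}$ is an initial part of $\gamma_v$ whenever $v'\in\gamma_v$. The paths either all start at one point, or all begin with horizontal half-lines coming from $\re v=-\infty$. Let $\kappa>0$ be a continuous function on $\cS$, which in the second case decays exponentially as $\re v\to-\infty$. Let $|\cdot|_v$ be a continuous family of norms on $\C^{13}$. For $\zeta\in\C^2$ put $|\zeta|=\max_l|\zeta_l|$.

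\begin{lemma}\label{l:ck}
Consider the equation
\[
Y_v=\mathcal A(v)Y+\mathcal G(v,\zeta,Y)+\sum_{l=1}^2\mathcal C_l(v,\zeta)Y_{\zeta_l},\qquad v\in\cS,\ |\zeta|<1,
\]
with holomorphic coefficients. Assume the following.
\begin{enumerate}
\item The propagator $\Pi$ of $Y_v=\mathcal AY$ satisfies $|\Pi(v,v')Y|_v\leq C_0|Y|_{v'}$ for $v'\in\gamma_v$.
\item With respect to $|\cdot|_v$, the norms of $\mathcal G(v,\zeta,0)$ and $\mathcal C_l(v,\zeta)$, and the Lipschitz constant of $\mathcal G(v,\zeta,\cdot)$ on the unit ball, are at most $\kappa(v)$.
\end{enumerate}
There is $c_0=c_0(C_0)>0$ such that if $\int_{\gamma_v}\kappa\,|dv'|\leq c_0$ for all $v$, then there is a holomorphic solution on $\cS\times\{|\zeta|<\frac12\}$ with $|Y|_v\leq1$. It is the limit of the Picard iteration with zero initial data.
\end{lemma}

\begin{proof}
Let $\mathsf d(v,\zeta)=1-|\zeta|-(2c_0)^{-1}\int_{\gamma_v}\kappa\,|dv'|$. The set $\{\mathsf d>0\}$ contains $\cS\times\{|\zeta|<\frac12\}$. For holomorphic functions on this set, define
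\[
\|Y\|=\sup\Big(|Y|_v+\mathsf d^{1/2}\sum_l|Y_{\zeta_l}|_v\Big).
\]
Write $H[Y]=\mathcal G(v,\zeta,Y)+\sum\mathcal C_lY_{\zeta_l}$, and set
\[
\mathcal KY(v,\zeta)=\int_{\gamma_v}\Pi(v,v')H[Y](v',\zeta)\,dv'.
\]
This is holomorphic, by Cauchy's theorem. If $\|Y\|,\|\tilde Y\|\leq1$, then
\[
|H[Y]-H[\tilde Y]|_v\leq\kappa\,\mathsf d^{-1/2}\|Y-\tilde Y\|.
\]
By Cauchy's estimate on discs of radius $\mathsf d/2$, the $\zeta$-derivatives of this difference are at most $3\kappa\,\mathsf d^{-3/2}\|Y-\tilde Y\|$. The same two bounds hold for $H[0]$, with $1$ in place of $\|Y-\tilde Y\|$. Using $\mathsf d$ as the variable of integration gives
\[
\int_{\gamma_v}\kappa\,\mathsf d^{-1/2}|dv'|\leq4c_0,\qquad\int_{\gamma_v}\kappa\,\mathsf d^{-3/2}|dv'|\leq4c_0\,\mathsf d(v,\zeta)^{-1/2}.
\]
Hence $\|\mathcal K0\|$ and the Lipschitz constant of $\mathcal K$ are at most $28C_0c_0$. For small $c_0$, $\mathcal K$ is a contraction of the unit ball.
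\end{proof}

\subsection{Construction of the solution}

Let $\alpha\in(0,\frac1{10})$ be an absolute constant, to be fixed in the proof of Lemma \ref{l:outer}. Given a small $\tau_0>0$, put
\[
\eps=e^{-1/(4\tau_0)},\qquad w=\delta\zeta_1,\qquad\tau=\tau_0(1+\delta\zeta_2).
\]
We choose $\delta=\delta(\alpha)>0$ so that, for all small $\tau_0$ and $|\zeta|<1$,
\begin{equation}\label{e:osc}
|\log\lambda-\log\eps|+2|\theta|\leq\tfrac\alpha8|\log\eps|.
\end{equation}
Any fixed power of $\tau_0^{-1}$ is absorbed by any positive power of $\eps$ once $\tau_0$ is small. We first solve near the axis, on the domain
\[
\cS=\cS_\infty\cap\{\re v<(1-\tfrac\alpha2)|\log\eps|\}.
\]
There $|s|\leq\eps^{-1}$ and $|r|\leq\eps^{3\alpha/8}\min(1,|s|)$.

\begin{lemma}\label{l:inner}
For small $\tau_0$, equation \eqref{e:first} has a solution $X$ which is holomorphic in $(v,\zeta)\in\cS\times\{|\zeta|<\frac12\}$ and satisfies
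\[
|X-X^a|\leq\eps^{3/10}\min(1,|s|^{9/2}).
\]
It is holomorphic in $r$ at $r=0$, where $X-X^a=O(r^5)$, and it comes from a solution of \eqref{e:sys}.
\end{lemma}

\begin{proof}
In the variables $(v,w,t)$, the equation for $Y=X-X^a$ is
\[
(I+\mathcal R)Y_v=\FF(X^a+Y)-\FF(X^a)+\mathcal E+rM_1Y_w+r^2M_2Y_t,
\]
where $\mathcal R=rpM_1+r^2(\lambda_t/\lambda)M_2$. Since $|\mathcal R|\leq C\tau_0^{-C}|r|$ is small, we may invert $I+\mathcal R$. We apply Lemma \ref{l:ck} with
\begin{gather*}
\mathcal A=D\FF(X^0),\qquad\mathcal G=(I+\mathcal R)^{-1}\big(\FF(X^a+Y)-\FF(X^a)+\mathcal E\big)-\mathcal AY,\\
|Y|_v=\frac{|Y|}{\eps^{14/5}\min(|s|^{9/2},|s|^{5/2})},\qquad\kappa=\eps^{\alpha/4}\min(1,|s|^{1/2}).
\end{gather*}
If $\re v\leq1$, let $\gamma_v$ be the horizontal half-line ending at $v$. Otherwise let it be the horizontal half-line ending at $v/\re v$, followed by the segment from there to $v$. These paths have slope at most $1$ in absolute value.

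The matrix $\mathcal A$ is bounded on $\cS_\infty$, and $\mathcal A-A_\pm=O(e^{-2|\re v|})$ as $\re v\to\pm\infty$. By \eqref{e:spec} and Gronwall's inequality, the propagator along a path is bounded by $Ce^{\frac92\re(v-v')}$ in the left half-plane and by $Ce^{\frac52\re(v-v')}$ in the right half-plane. This gives hypothesis (1) with an absolute constant.

If $|Y|_v\leq1$, then $|Y|\leq\eps^{3/10}\min(1,|s|^{9/2})$. By Lemma \ref{l:approx}, the Lipschitz constant of $\mathcal G$ and the norms of the $\mathcal C_l$ are at most
\[
C\tau_0^{-C}|r|+C\eps^{3/10}\min(1,|s|)\leq\kappa.
\]
By the same lemma and \eqref{e:osc},
\[
|\mathcal G(v,\zeta,0)|_v\leq C\tau_0^{-C}\eps^{1/5-3\alpha/8}\min(1,|s|^{1/2})\leq\kappa.
\]
Finally, $\int_{\gamma_v}\kappa\,|dv'|\leq C\eps^{\alpha/4}|\log\eps|$, which tends to zero with $\tau_0$. So Lemma \ref{l:ck} applies.

The iteration preserves $2\pi i$-periodicity in $\{\re v<-1\}$. Hence $Y$ is a holomorphic function of $s$ on a punctured disc. Being $O(|s|^{9/2})$, it extends across $s=0$ and is $O(s^5)$. The difference $Z$ between the third block of $X$ and $ru_w$ solves $\vartheta Z=Z$ and is $O(r^5)$, so it vanishes. Thus $X$ comes from a solution of \eqref{e:sys}.
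\end{proof}

To continue this solution to a radius independent of $\tau_0$, we use the gauge symmetry
\[
\phi\mapsto e^{2\qi\theta}\phi,\qquad\beta\mapsto\beta-r\theta_w=\beta-rk,\qquad\Gamma\mapsto\Gamma-r^2\LL\theta=\Gamma-2r^2kp
\]
of \eqref{e:sys}. For complex $\theta$, the first map means rotation of $(\phi_1,\phi_2)$ through the angle $2\theta$, and it has norm at most $e^{2|\theta|}$. Denote the transformed solution by $\tilde X$.

Let $r_1=\eps^\alpha$. By \eqref{e:osc}, the value $v=\log r_1-\log\lambda$ lies in $\cS$, and there $|W|,|\lambda|^2\leq\eps$. From \eqref{e:approx} and Lemma \ref{l:inner} we get $|\tilde X|\leq C\eps^{3/10-\alpha/8}$ at $r=r_1$, for $|\zeta|<\frac12$. Cauchy's estimate then gives
\begin{equation}\label{e:data}
|\tilde X|+|\partial_\zeta\tilde X|=o(\eps^{1/4})\qquad\text{for }r=r_1,\ |\zeta|<\tfrac14.
\end{equation}

\begin{lemma}\label{l:outer}
There is $r_2>0$ such that, for all small $\tau_0$, $\tilde X$ continues analytically to $r_1\leq r<r_2$, $|\zeta|<\frac18$. There it satisfies $|\tilde X|\leq2\eps^{1/8}$.
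\end{lemma}

\begin{proof}
We apply Lemma \ref{l:ck} in the variable $r$, on the convex domain
\[
\{|\arg r|<\pi/4,\ r_1/2<\re r<r_2\},
\]
with straight paths from $r_1$ and with $\mathcal A=r^{-1}A_+$. Put $\ell=r_1+|r-r_1|$, so that $|r|\leq\ell\leq5|r|\leq8r_2$. Write $Y=(Y',Y'')$, where $Y'$ is the first block, and set
\[
|Y|_r=\frac{(1+\ell/\tau_0)|Y'|+|Y''|}{\omega},\qquad\omega=\eps^{1/4}(\ell/r_1)^Ne^{N(\ell-r_1)/\tau_0}.
\]
For a solution of $rY_r=A_+Y$ along a path, the logarithmic $\ell$-derivative of the numerator is at most $N(1/\ell+1/\tau_0)$, for a suitable absolute constant $N$. With this $N$, hypothesis (1) holds with $C_0=1$. We now fix $\alpha=\frac1{16(N+1)}$ and require $32Nr_2\leq\frac1{16}$. Then
\[
\omega/r_1\leq\eps^{1/4-(N+1)\alpha-32Nr_2}\leq\eps^{1/8}.
\]

Let $X^1=(r/r_1)^{A_+}\tilde X(r_1)$. By \eqref{e:data}, $X^1$ and its $\zeta$-derivatives have $|\cdot|_r$-norm at most $1$. Put $\mathcal Q(X)=\FF(X)-A_+X$. Then $X^1+Y$ solves \eqref{e:first} if
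\[
Y_r=\frac{A_+Y}r+\frac{\mathcal Q(X^1+Y)}r+\frac{M_1}\delta\,\partial_{\zeta_1}(X^1+Y)-\frac{rM_2}{\delta\tau_0}\,\partial_{\zeta_2}(X^1+Y).
\]
The map $\mathcal Q$ vanishes to second order at the origin, and its first block is zero. So the second term has norm and Lipschitz constant at most $C\omega/r_1\leq1$. By their block structure, $M_1$ and $rM_2/\tau_0$ have norm at most an absolute constant with respect to $|\cdot|_r$.

After dilating $\{|\zeta|<\frac14\}$ to the unit polydisc, hypothesis (2) therefore holds with the constant $\kappa=C/\delta$. If $r_2$ is a small multiple of $\delta$, then $\int_{\gamma_r}\kappa\leq c_0$, and Lemma \ref{l:ck} gives a solution with $|X^1+Y|\leq2\omega\leq2\eps^{1/8}$. It has the same Cauchy data as $\tilde X$ at $r=r_1$, so it is the analytic continuation of $\tilde X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:example}]
Undoing the gauge change, we have for each small $\tau_0$ an analytic solution $X$ of \eqref{e:first} on the real region
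\[
0\leq r<r_2,\qquad|w|<\delta/8,\qquad|\tau-\tau_0|<\delta\tau_0/8.
\]
By analytic continuation it comes from a solution of \eqref{e:sys} throughout. Expand $X=\sum X_j(w,t)r^j$ at $r=0$. The coefficients $X_0=X_-,X_1,\dots,X_4$ are those of $X^a$. Equation \eqref{e:first} expresses $(j-A_-)X_j$ in terms of the lower coefficients, and $j-A_-$ is invertible for $j\geq5$ by \eqref{e:spec}. So $X$ is the only analytic solution with these first five coefficients.

This uniqueness has three consequences. First, $X$ is real. Second, it has the parities required in Lemma \ref{l:reduction}, because \eqref{e:sys} is invariant under $(r,\beta)\mapsto(-r,-\beta)$. Third, the solutions for different $\tau_0$ agree on overlaps. Also \eqref{e:axis} holds, since it holds for $X^a$. Lemma \ref{l:reduction} now gives a smooth solution to Yang-Mills flow on
\[
B^4_{r_2}\times(-\delta/8,\delta/8)\times(-\tau_1,0)
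\]
for some $\tau_1>0$.

We estimate its curvature at $\tau=\tau_0$. The right side of \eqref{e:curv} is a polynomial in $X$ which vanishes at $0$, and it takes the same value at $X$ and $\tilde X$. At $X^0$ it equals $24U^2W^2$. For $r\leq r_1$ we compare $X$ with $X^0$ using Lemmas \ref{l:approx} and \ref{l:inner}. For $r\geq r_1$ we use Lemma \ref{l:outer} and $W\leq\eps$. For some $c>0$ this gives
\[
\Big||F|^2-\frac{24\lambda^4}{(r^2+\lambda^2)^4}\Big|\leq C\eps^c\,r^{-4}\min(1,r/\lambda)\qquad\text{for }0<r<r_2.
\]
The fraction on the left is $|F|^2$ for the basic instanton of scale $\lambda$. The integral of the right side over $B^4_{r_2}$ is $O(\eps^c|\log\eps|)$. Moreover $\lambda/\sqrt\tau\to0$ as $t\to0$, uniformly for $|w|<\delta/8$.

It follows that the energy is bounded, that $F\to0$ locally uniformly in $\{y\neq0\}$, and that $e\,dV\rightharpoonup E_1\HH^1\res\{y=0\}$. The Gaussian density at time $0$ equals $E_1$ at every point of the axis. By \eqref{e:semi}, $D^*F$ is square integrable up to time $0$ over any smaller region. Finally, take the product with $\R^{n-5}$, restrict to a small parabolic ball about the origin, and rescale it to unit size.
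\end{proof}

\end{document}
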